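\documentclass[oneside,reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{{\bf Remark}}[section]
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Singularity formation for resistive Hall-MHD]{Singularity formation for the incompressible Hall-MHD equations with fractional resistivity and a smooth force}
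\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hall term produces singularities in finite time for every resistivity $(-\Delta)^\al$ with $0<\al<1$. This includes the whole range $\frac12<\al<1$, where the Cauchy problem is locally well-posed. The solution of the viscous Hall-MHD system that we construct is periodic and $2\frac12$ dimensional. It starts from rest in a uniform magnetic field and is driven by a body force that is smooth for all time. The induction equation is not forced. The $L^2$ norm of the current tends to infinity, while the velocity remains bounded in $C^1$ and the magnetic field never vanishes. A similar result holds for electron MHD. For $\al=1$ we show that there is no a priori estimate polynomial in the data, the force and the inverse resistivity. The mechanism is an infinite sequence of resonant energy transfers between whistler waves.
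\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is about the breakdown of smooth solutions of the incompressible viscous Hall-MHD equations with fractional resistivity,
\begin{equation}\label{hmhd}
\begin{cases}
\p_tu+u\cdot\nabla u+\nabla \mathsf p=(\nabla\times B)\times B+\nu\Delta u+f,\\
\p_tB-\nabla\times(u\times B)+\nabla\times((\nabla\times B)\times B)+\eta(-\Delta)^\al B=0,\\
\operatorname{div}u=\operatorname{div}B=0,
\end{cases}
\end{equation}
on $\T^3=(\mathbb R/2\pi\mathbb Z)^3$. Here $u$ is the velocity, $B$ the magnetic field, $\mathsf p$ the pressure and $f$ a body force. We take $\nu,\eta>0$ and $0<\al\le1$. If the ions are held at rest, one obtains the electron MHD equation with an electromotive force $F$,
\begin{equation}\label{emhd}
\p_tB+\nabla\times((\nabla\times B)\times B)+\eta(-\Delta)^\al B=\nabla\times F,\qquad\operatorname{div}B=0.
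\end{equation}
Smooth solutions of both systems are unique, by the $L^2$ estimate for the difference of two solutions.

The Hall term $\nabla\times((\nabla\times B)\times B)$ dominates the other nonlinear terms at small scales, and it plays a central part in the theory of magnetic reconnection. We refer to \cite{lighthill,adfl} for the derivation of the model. For $\al=1$, local existence, global existence for small data and blow-up criteria were obtained in \cite{cdl,cl}. Global regularity for large data is open even in $2\frac12$ dimensions, that is, for fields independent of $x_3$.

Chae and Weng \cite{cw} showed that without resistivity the Hall term prevents global well-posedness. They found a Burgers structure for axisymmetric azimuthal fields, and left open whether the system is even locally well-posed. Local existence and blow-up within that symmetry class were proved for inviscid flows in \cite{jkl}. Jeong and Oh \cite{jo1,jo2} then showed that the non-resistive system is ill-posed near degenerate fields. Their ill-posedness results extend to $\al<\frac12$; see also \cite{yz}. In contrast, non-resistive electron MHD on $\mathbb R^3$ is locally well-posed near a uniform field \cite{jo3}. Dai \cite{dai} constructed blow-up for forced electron MHD without resistivity.

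For $\al>\frac12$ the picture is different. Chae, Wan and Wu \cite{cww} proved local well-posedness for arbitrary smooth data; see \cite{wu} for electron MHD in critical spaces. In this range the resistivity is of higher order than the Burgers term of \cite{cw}, so that mechanism is no longer available. The recent construction of Navier--Stokes blow-up with a smooth force \cite{openai,lr} gives singular solutions of \eqref{hmhd} with $B\equiv0$. It does not involve the Hall term, and it has no counterpart in $2\frac12$ dimensions. To our knowledge it was not known, on the torus or in the whole space, whether the Hall term can create a singularity from smooth data and smooth forces for any $\al>\frac12$. We show that it can for every $\al<1$.

We now describe the setting. Let $e=(1,\sqrt2,0)/\sqrt3$. All our fields are independent of $x_3$. We use rotated horizontal coordinates $\mathbf x=(x,y)$ in which $e=(1,0,0)$. The Fourier frequencies then form a rotated copy $\Gamma$ of $\mathbb Z^2$, and
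\begin{equation}\label{dio}
|k_x|\ge c|k|^{-1}\qquad\text{for }k=(k_x,k_y)\in\Gamma\setminus\{0\}.
\end{equation}
Write $B=(\psi_y,-\psi_x,b)$ with $\psi=y+\chi$, and put $\{g,h\}=g_xh_y-g_yh_x$. The Hall term alone gives
\begin{equation}\label{ideal}
\chi_t+b_x=-\{b,\chi\},\qquad b_t-\Delta\chi_x=\{\Delta\chi,\chi\}.
\end{equation}
For each $k$ with $k_x\ne0$, the linear part of \eqref{ideal} has the whistler wave solution
\begin{equation}\label{wave}
(\chi,b)=z\,(\si^{-1},1)\,e^{i(k\cdot\mathbf x-\om t)}+\text{c.c.},\qquad\si=|k|\operatorname{sgn}k_x,\quad\om=\si k_x>0.
\end{equation}
Our solutions are built from at most eight such waves at a time, together with their nonlinear corrections.

\begin{theorem}[Hall-MHD, $0<\al<1$]\label{thmA}
Let $\nu,\eta>0$, $0<\al<1$ and
\[
\frac{1-\al}2<s_0<\min\Big\{\frac12,1-\al\Big\}.
\]
There is a force $f\in C_c^\infty(\T^3\times(0,\infty))$, independent of $x_3$, such that \eqref{hmhd} with initial data $(u,B)=(0,e)$ has a smooth solution on $[0,1)$ which satisfies
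\begin{equation}\label{rate}
\|B(t)\|_{H^s}\ge c_s(1-t)^{-\frac{s-s_0}{2\al}}
\end{equation}
for every $s>s_0$ and all $t$ close to $1$. In particular $\|\nabla\times B(t)\|_{L^2}\to\infty$, and there is no global smooth solution. Moreover $|B-e|\le\frac12$, and $(u,B)$ is bounded in $C^{1+s}\times C^s$ on $[0,1)$ for $0<s<s_0$.
\end{theorem}

\begin{remark}
The singularity is caused by the Hall term. Without that term, the bounds on $\|\nabla u\|_{L^\infty}$ and $\|B\|_{L^\infty}$ and the usual energy estimate would keep $(u,B)$ bounded in $H^1$.
\end{remark}

\begin{theorem}[Electron MHD, $0<\al<1$]\label{thmB}
For the same $\eta,\al,s_0$ there is $F\in C_c^\infty(\T^3\times(0,\infty))$, independent of $x_3$, such that \eqref{emhd} with initial data $B=e$ has a smooth solution on $[0,1)$ with all the properties of $B$ stated in Theorem \ref{thmA}.
\end{theorem}

Our last result concerns the standard resistivity.

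\begin{theorem}[Hall-MHD, $\al=1$]\label{thmC}
Let $\al=1$, $\nu>0$ and $s,N\in\mathbb N$. For all sufficiently small $\eta>0$ there is a smooth solution of \eqref{hmhd} on an interval $[0,T]\subset[0,1]$, independent of $x_3$, such that
\begin{gather*}
\|(u,B-e)(0)\|_{H^s}\le\eta^{-s},\qquad\|f\|_{C^s(\T^3\times[0,T])}\le\eta,\\
\|\nabla\times B(T)\|_{L^2}\ge\eta^{-N}.
\end{gather*}
\end{theorem}

\begin{remark}
Since $N$ is independent of $s$, the standard $2\frac12$ dimensional system has no a priori $H^1$ bound that is polynomial in $\eta^{-1}$ and in Sobolev norms of the data and the force. We do not prove blow-up for $\al=1$, and we do not remove the force. The construction uses the periodic setting.
\end{remark}

Here is the idea of the proof. We start with two waves travelling in nearly opposite directions. By a four-wave instability each turns into a wave with almost twice the time frequency, and a by-product of very small energy. A second instability sends the by-products to much higher wave numbers, where the resistivity destroys them. A third converts the two remaining waves into a copy of the original pair, with wave vectors almost $\sqrt2$ times as long. The force only supplies the seeds of the instabilities and removes remainders. To keep it smooth, all of these must be smaller than every negative power of the wave number. Each transfer must therefore be complete to that accuracy, in spite of the damping. We achieve this by a shooting argument.

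Chains of heteroclinic transfers between resonant modes were introduced by Colliander, Keel, Staffilani, Takaoka and Tao \cite{ckstt} for the cubic Schr\"odinger equation. Tao \cite{tao} obtained blow-up for an averaged Navier--Stokes equation from a self-replicating sequence of transfers. Ghisi and Gobbino \cite{gg} showed for Kirchhoff equations that a heteroclinic connection between two frequencies, if one exists, can be iterated to give blow-up with a smooth force. The amplification of very small seeds supplied by a regular force is also the strategy of C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{cm,cmz}. We use ideas from all of these works.

In Section \ref{sec2} we reduce the dynamics of finitely many waves to ordinary differential equations and study a single transfer. The theorems are proved in Section \ref{sec3}.

\section{Some estimates for interacting whistler waves}\label{sec2}

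Let $\la$ be large. In the variables $\la\mathbf x$, $\la^2t$, the unforced system \eqref{hmhd} becomes
\begin{equation}\label{scaled}
\begin{aligned}
\p_tu&=\nu\Delta u+\la^{-1}\mathbb P(B\cdot\nabla B-u\cdot\nabla u),\\
\p_tB&=-m(-\Delta)^\al B+\la^{-1}\nabla\times(u\times B)-\nabla\times((\nabla\times B)\times B),
\end{aligned}
\end{equation}
where $m=\eta\la^{2\al-2}$ and $\mathbb P$ is the Leray projection. The frequencies now lie in $\la^{-1}\Gamma$. The waves will have amplitudes of order $\ve$. We let $n$ be an integer and assume that, for a fixed $c_0>0$,
\begin{equation}\label{H}
\frac n{10}\le\log\la\le n,\qquad\max\Big\{\frac m{\ve^2},\ \frac{\ve^4}m,\ \frac1{\la\ve^2}\Big\}\le\la^{-c_0}.
\end{equation}
In particular $\la^{-1/2}\le\ve\le\la^{-c_0}$.

A quantity is \emph{moderate} if it is $O(n^C)$, \emph{moderately positive} if it is at least $n^{-C}$, and \emph{negligible} if it is $O(\la^{-c})$ for some $c>0$. Constants may depend on all fixed parameters, including the order $p$ below, but not on $n$, $\la$, $m$ or $\ve$. The symbol $o(1)$ refers to $n\to\infty$. We put
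\[
\vp(k)=|k|k_x,\qquad\cD(K,\Om)=\Om^2-\vp(K)^2,\qquad k\times k'=k_xk'_y-k_yk'_x.
\]

\subsection{Avoiding unwanted resonances}

A \emph{family} is a list of wave vectors $k_1,\dots,k_r\in\mathbb R^2$ of moderate length, with $|k_j|\ge c$ and $c\le\om_j\le C$, together with at most three \emph{pairs}. A pair is a vector $\pi=\one_i+\one_j\in\mathbb Z^r$, where the $\one_j$ are the standard basis vectors. Different pairs have disjoint supports, and we allow $i=j$ in one of them. For $l\in\mathbb Z^r$ let
\[
(K_l,\Om_l)=\sum_jl_j(k_j,\om_j),\qquad|l|=\sum_j|l_j|.
\]
We require all pairs to have the same sum $(K_\pi,\Om_\pi)=(K_0,\Om_0)$. Waves that belong to no pair are \emph{spectators}.

We write $l\equiv l'$ if $l-l'$ is an integer combination of differences of pairs. If there is only one pair this is equality, so we may then regroup the waves freely. If $l\equiv\one_j$, then $\sum_il_i=1$ and
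\begin{equation}\label{class}
\begin{cases}
l_j=1&\text{if $j$ is a spectator},\\
l_j-l_i=1&\text{if $\one_i+\one_j$ is a pair with $i\ne j$},\\
l_j\text{ is odd}&\text{if $2\one_j$ is a pair}.
\end{cases}
\end{equation}
The family is \emph{regular of order $p$} if $|\cD(K_l,\Om_l)|$ is moderately positive whenever $|l|\le p$ and $l\not\equiv0,\pm\one_1,\dots,\pm\one_r$. By \eqref{class}, deleting the waves of a pair preserves regularity. So does replacing every $k_j$ by $-k_j$.

New pairs are taken from the curve
\[
\mathcal C=\{k:\ \vp(k)+\vp(k-K_0)=\Om_0\}.
\]
Indeed, if $k\in\mathcal C$ and $k_x>\max\{0,K_{0x}\}$, then $k$ and $K_0-k$ form a pair with sum $(K_0,\Om_0)$. Since $\p_{k_x}\vp\ge|k|\ge|\p_{k_y}\vp|$, the curve is a graph over the $k_y$ axis with slope at most $1$ in absolute value. If $\cD(K_0,\Om_0)\ne0$, it avoids $0$ and $K_0$ and is analytic.

\begin{lemma}\label{arc}
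Let $j\ne0$ be an integer. There is $C$ such that the following holds for all large $R$. Suppose that $(K_0,\Om_0)$ and $(K',\Om')$ have length at most $R$, and that $|K_{0x}|$ and $|\cD(K_0,\Om_0)|$ are at least $R^{-1}$. If $|j|=1$, suppose also that $(K',\Om')$ has distance at least $R^{-1}$ from $0$ and from $-j(K_0,\Om_0)$. Then every arc of $\mathcal C$ over an interval of length $R^{-1}$ in $[-R,R]$ contains a subarc of length $R^{-C}$ on which
\[
|\cD(jk+K',\,j\vp(k)+\Om')|\ge R^{-C}.
\]
\end{lemma}

\begin{proof}
We first show that the function cannot vanish on an arc. If it did, it would vanish on all of $\mathcal C$ by analyticity. With $k^*=-K'/j$ we would have
\begin{equation}\label{ident}
\vp(k)+\Om'/j=J\vp(k-k^*),\qquad J=\pm j.
\end{equation}
Write $K_0=2(\kappa,\beta)$, $k=(\kappa+\xi,\beta+y)$ and $k-k^*=(\kappa'+\xi,\beta'+y)$, and let $\varsigma=\operatorname{sgn}y$. As $|y|\to\infty$ on $\mathcal C$ we have $\xi\to0$, and
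\[
\vp(k-k^*)=(\kappa'+\xi)(|y|+\varsigma\beta')+\frac{\kappa'^3}{2|y|}+o(|y|^{-1}).
\]
Using this expansion with $0$ and $K_0$ in place of $k^*$, the equation of $\mathcal C$ gives $\xi=q/|y|+o(y^{-2})$, where $q=\Om_0/2-\varsigma\kappa\beta$. Hence
\[
\vp(k-k^*)=\kappa'|y|+(q+\varsigma\kappa'\beta')+\frac{\varsigma\beta'q+\kappa'^3/2}{|y|}+o(|y|^{-1}).
\]
The leading terms of \eqref{ident} give $\kappa=J\kappa'$. Since $\kappa\neq0$, the sign of $J$ is the same at both ends of $\mathcal C$. The part of the constant term that is odd in $\varsigma$ gives $\beta'=J\beta$. The part of the next term that is even in $\varsigma$ gives
\[
(J^2-1)\Big(\kappa\beta^2+\frac{\kappa^3}{2J^2}\Big)=0.
\]
Thus $|j|=1$. If $J=1$, then $(K',\Om')=0$. If $J=-1$, then $(K',\Om')=-j(K_0,\Om_0)$. Both cases are excluded.

For fixed $R$ the allowed parameters and intervals form a compact set. The maximum over the arc of the modulus of our function therefore has a positive minimum over this set. That minimum is a semialgebraic function of $R$. A semialgebraic function of one variable grows at most polynomially \cite[Proposition 2.6.1]{bcr}. Applying this to the reciprocal, we see that the minimum is at least $R^{-C}$. Our function has Lipschitz constant at most $R^C$, which gives the subarc.
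\end{proof}

\begin{lemma}\label{extend}
Consider a regular family of order $3p$, $p\ge2$, for which $|K_{0x}|$ is moderately positive. Take an arc of $\mathcal C$ of moderately positive length, on which adjoining the pair $(k,K_0-k)$ gives a family. Then the arc contains a point for which the enlarged family is regular of order $p$.
\end{lemma}

\begin{proof}
Let $\pi$ be one of the old pairs. An integer vector of length at most $p$ for the enlarged family is equivalent to $j\one_{\rm new}+l$, where $|j|\le p$, $|l|\le2p$, and $l$ involves only old waves. The case $j=0$ is covered by the hypothesis. If $|j|=1$ and $l\equiv0$ or $l\equiv-j\pi$, there is nothing to prove.

In all other cases Lemma \ref{arc} applies with a moderate $R$. Indeed, the old regularity shows that $|\cD(K_0,\Om_0)|$ is moderately positive, and so is $|(K_{l'},\Om_{l'})|$ for every $l'\not\equiv0$ with $|l'|\le3p$. We apply the lemma to the finitely many $(j,l)$ in turn, passing to a subarc each time.
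\end{proof}

\subsection{The cubic interactions}

We describe a complex exponential in \eqref{wave} by $(k,\si)$. Its conjugate is $(-k,\si)$. Take two such exponentials with unit amplitudes, and put
\[
K=k_1+k_2,\quad\Om=\si_1k_{1x}+\si_2k_{2x},\quad\Sigma=\si_1+\si_2,\quad A=\frac{(k_1\times k_2)(\si_1-\si_2)}{\si_1\si_2}.
\]
They contribute $A(1,\Sigma)e^{i(K\cdot\mathbf x-\Om t)}$ to the right sides of \eqref{ideal}. The response has amplitude
\[
(\chi,b)=\frac{iA}{\cD(K,\Om)}\big(\Om+\Sigma K_x,\ |K|^2K_x+\Sigma\Om\big).
\]
Let this interact with a third exponential, and project on a resonant wave $(k_4,\si_4)$ by $(\chi,b)\mapsto\frac12(\si_4\chi+b)$. The contribution to $\dot z_4$ is $i\cT(1,2,3;4)$, where
\begin{equation}\label{tree}
\cT=\frac{A\,(k_3\times K)}{2\si_3\cD(K,\Om)}\Big[(\si_3\si_4+\si_3^2-|K|^2)(\Om+\Sigma K_x)-\si_4(|K|^2K_x+\Sigma\Om)\Big].
\end{equation}
There is no contribution when $k_1$ and $k_2$ are parallel. From now on the factor $e^{-i\om t}$ is included in the amplitude $z$.

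\begin{lemma}\label{ham}
For a regular family of order at least $3$, the amplitude equations of \eqref{ideal} up to third order are $\dot z_j=-i\om_j\,\p\cH/\p\bar z_j$, where
\[
\cH=\sum_j|z_j|^2+\sum_{i<j}c_{ij}|z_i|^2|z_j|^2+2\Re\sum_{\{\pi,\pi'\}}d_{\pi\pi'}z^\pi\bar z^{\pi'}.
\]
The last sum runs over sets of two different pairs. The coefficients are real and are given by \eqref{tree}. In particular,
\begin{equation}\label{cij}
c_{ij}=c_{ji}=-\om_i^{-1}\big[\cT(i,j,\bar j;i)+\cT(i,\bar j,j;i)\big].
\end{equation}
\end{lemma}

\begin{proof}
Only the Hamiltonian form needs proof. We work with formal series in the amplitudes, and $\langle\cdot\rangle$ selects the monomials $z^a\bar z^{a'}$ with $a-a'\equiv0$. Define $\xi$ and $w$ by
\[
\psi(x,y+\xi(x,y))=y,\qquad w(x,y)=(1+\xi_y)\,b(x,y+\xi).
\]
At the point $(x,y+\xi)$ we have
\[
\Delta\psi=\p_y\frac{1+\xi_x^2}{2(1+\xi_y)^2}-\p_x\frac{\xi_x}{1+\xi_y}.
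\]
The chain rule therefore turns \eqref{ideal} into
\[
\xi_t=\p_x\frac{\delta\mathcal E}{\delta w},\qquad w_t=\p_x\frac{\delta\mathcal E}{\delta\xi},\qquad\mathcal E=\frac12\Big\langle\frac{|\nabla\xi|^2+w^2}{1+\xi_y}\Big\rangle,
\]
with $\langle w\rangle=\langle b\rangle=0$. This system is Hamiltonian with a constant Poisson operator.

Expand $\mathcal E=\mathcal E_2+\mathcal E_3+\cdots$ and $(\xi,w)=X_1+X_2+\cdots$. Here $X_1$ is $(-\chi,b)$ for the sum of the waves, so $\mathcal E_2(X_1)=2\sum|z_j|^2$. There are no quadratic resonances, and $X_2$ is obtained from $\mathcal E_3'(X_1)$ by a symmetric operator. The solvability condition at third order is therefore the stated system, with the usual Birkhoff normal form
\[
2\cH=\mathcal E_2(X_1)+\mathcal E_4(X_1)+\tfrac12\mathcal E_3'(X_1)X_2.
\]
It is also the solvability condition in the variables $(\chi,b)$, because the change of variables maps formal solutions to formal solutions. The quartic monomials with $a-a'\equiv0$ are those listed and the $|z_j|^4$. The latter have coefficient zero by \eqref{tree}.
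\end{proof}

\begin{lemma}\label{opposite}
Consider two pairs $k_1=-k_2=k$ and $k_3=-k_4=k'$ with $\vp(k)=\vp(k')>0$. Let $R=|k'|/|k|>1$, let $\mu$ be the cosine of the angle between $k$ and $k'$, and let $\Xi=(k\times k')^2/\vp(k)^2$. If the denominators below do not vanish, then $c_{12}=c_{34}=0$ and
\begin{gather*}
c_{13}=c_{24}=\Xi\,\phi(R),\qquad c_{14}=c_{23}=\Xi\,\phi(-R),\qquad
d=-\frac{4\Xi R^2\mu(1+\mu)}{(1+R^2)^2-4R^2\mu^2},
\end{gather*}
where
\begin{align*}
\phi(\si)={}&\frac1\si-\frac{\si(1+\mu)}{1+\si^2-2\si\mu}\\
&+\frac{\si-1}\si\cdot\frac{\mu\si^3+5\mu\si^2+(3+2\mu)\si+1}{(1+\si^2+2\si\mu)(1+\si)^2-4\si^2}.
\end{align*}
As $R\to\infty$ we have, uniformly in $k$,
\begin{equation}\label{limit}
c_{13},\,c_{14}=-4\mu^2+o(1),\qquad d=-4\mu(1+\mu)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
The coefficients are invariant under scaling and under $(k,\si)\mapsto(-k,-\si)$. Take $|k|=1$ and put $h=k_x$.

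In \eqref{cij} with $i=1$, let the wave $j$ have speed $\si=\pm R$. The term $\cT(1,\bar j,j;1)$ has $\Om=0$, $K_x=h(1-\si^{-1})$ and $|K|^2=1+\si^2-2\si\mu$. It gives the first two terms of $\phi$. The term $\cT(1,j,\bar j;1)$ has $\Om=2h$, $K_x=h(1+\si^{-1})$ and $|K|^2=1+\si^2+2\si\mu$. It gives the third.

Next, $-hd=\cT(\bar2,3,4;1)+\cT(\bar2,4,3;1)$. Both terms have $\Om=0$, and they equal
\[
-\frac{(k\times k')^2\,\si(1+\mu)}{h(1+\si^2+2\si\mu)},\qquad\si=\pm R.
\]
Finally, $\phi(\si)=-4\mu^2\si^{-2}+O(|\si|^{-3})$. Also $\Xi/R^2\to1$, because $k'_x=h/R$.
\end{proof}

We next fix the shape of the cascade. Let
\[
P=\tfrac1{25}(12,\sqrt{481}),\qquad G(S,P)=\vp(S)+\vp(S-2P)-2\vp(P).
\]
Then $G=0$ at $S=\frac1{25}(24,7)$. At this point $|S|=|P|=1$, $2P-S=(0,\ell)$ with $\ell=1.4745\ldots$, and $\p G/\p S_y=S_xS_y\ne0$. Hence for small $\delta\ge0$ there is a nearby solution $S$ of $G=0$ with $S_x=2P_x+\delta$. We set
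\[
D=2P-S,\qquad\rho^2=\vp(S)/\vp(P)=2-\delta|D|/P_x.
\]
For $\delta>0$ the pairs $(P,P)$ and $(S,D)$ have the same sum. The same is true of $(S,-S)$ and $(\rho P,-\rho P)$. Put $g_1=\nabla_SG$ and $g_2=-\nabla_PG$.

\begin{lemma}\label{shape}
For small $\delta>0$ the following hold.
\begin{enumerate}
\item[(i)] $c_{P,S}=O(\delta)$, and $c_{\pm P,D}$ and $c_{\pm S,D}$ are bounded. As $\delta\to0$, the coefficient $c_{P,-S}=c_{-P,S}$ has a limit $c_*\ne0$. The coefficient $d$ of the pairs $(P,P)$ and $(S,D)$ also has a nonzero limit.
\item[(ii)] For the pairs $(S,-S)$ and $(\rho P,-\rho P)$ we have $|c_{13}+c_{14}|<|d|$.
\item[(iii)] The vectors $g_1,g_2$ are linearly independent, and there is $v\in\mathbb R^2$ with
\[
g_2\cdot v=\rho\,g_1\cdot v,\qquad v\cdot P<0<v\cdot S,\qquad v\cdot D\ne0,\qquad v_x\ne0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to compute at $\delta=0$, where $\mu=P\cdot S=0.7064\ldots$ and the wave $D$ has speed $-\ell$.

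(i) The denominators for $c_{P,S}$, $c_{\pm P,D}$, $c_{\pm S,D}$ and $d$ are $K_x^2(1-|K|^2)$, where $K$ is one of $P\pm S$, $P\pm D$, $S\pm D$. None vanishes, since $|P-S|^2=|P-D|^2\approx0.587$ and the other squared lengths exceed $2$. The coefficient $c_{P,S}$ contains the factor $|P|-|S|=O(\delta)$. Formula \eqref{tree} gives
\[
c_*=\frac{2(P\times S)^2}{P_x^2}\Big(\frac{|P+S|^2}{1-9|P+S|^2}+\frac{|P-S|^2}{9-|P-S|^2}\Big),
\]
and the two fractions in the bracket are approximately $-0.115$ and $0.070$. It also gives
\[
d=-\om_S^{-1}\cT(P,\bar D,P;S)=\tfrac14\ell(\ell+1)(3-\ell)\neq0.
\]

(ii) In Lemma \ref{opposite} we have $R=\sqrt2$, $\phi(\sqrt2)\approx-1.476$, $\phi(-\sqrt2)\approx-0.186$ and $d/\Xi\approx-1.926$.

(iii) We have
\begin{align*}
g_1&=(1+\ell,0)+S_xS\approx(3.396,\,0.269),\\
g_2&=2(1+\ell,0)+2P_xP\approx(5.410,\,0.842).
\end{align*}
Thus $g_2-\sqrt2g_1\approx(0.607,0.462)$. Let $v\approx(0.462,-0.607)$ be this vector rotated by a right angle. Then $v\cdot S\approx0.27$ and $v\cdot P\approx-0.31$.
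\end{proof}

\subsection{Reduction to ordinary differential equations}

A \emph{lattice version} of a family is obtained by moving each $k_j$ by $O(n^C\ve^2)$ to a point of $\la^{-1}\Gamma$, so that the pairs still have equal sums of wave vectors. Their sums of time frequencies may then differ by $O(n^C\ve^2)$. We call these differences the \emph{detunings}.

Suppose the lattice vectors of the first pair are given. In any other pair we can move one vector in the $k_x$ direction, round it to the lattice, and adjust its partner. Since $\p_{k_x}\vp\ge|k|$ and $(\la\ve^2)^{-1}$ is negligible, we obtain the following fact.
\begin{equation}\label{detune}
\parbox{0.8\textwidth}{Each detuning, divided by $\ve^2$, can be given any moderate value up to a negligible error.}
\end{equation}
From now on $k_j$, $\om_j$ and $r_j=|k_j|^{2\al}$ refer to the lattice version, while $\cH$ keeps the coefficients of the original family.

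\begin{lemma}\label{reduce}
Take a lattice version of a regular family of order $p\ge3$. There are a polynomial system
\begin{equation}\label{ode}
\dot z_j=-i\om_j\frac{\p\cH}{\p\bar z_j}-mr_jz_j+\mathcal R_j(z,\bar z)
\end{equation}
and a real, divergence free, mean zero field
\[
\cW(z)=\sum_{1\le|a|+|a'|\le p}\cW_{aa'}\,z^a\bar z^{a'}e^{iK_{a-a'}\cdot\mathbf x}
\]
with the following properties.
\begin{enumerate}
\item[(a)] The coefficients $\cW_{aa'}$ are moderate, and their velocity components are $O(n^C/\la)$. The linear coefficients differ negligibly from those of the waves \eqref{wave}.
\item[(b)] For $|z|\le C\ve$ we have $|\mathcal R_j|\le n^C\ve^4(|z_j|+|z_{j'}|)$. Here $j'$ is the partner of $j$, and $j'=j$ for a spectator.
\item[(c)] If $z(t)$ solves \eqref{ode}, then $(u,B-e)=\cW(z(t))$ solves \eqref{scaled} up to an error of the same form as $\cW$, with moderate coefficients and with degrees between $p+1$ and $2p$.
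\item[(d)] Setting the amplitudes of a pair to zero gives the field and the system of the smaller family. In the original variables, the terms of a given degree depend neither on $p$ nor on $\la$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write \eqref{scaled} as $\p_tU=\mathcal LU+\mathcal N(U,U)$, where $U=(u,B-e)$. On divergence free fields the symbol $\mathcal L(K)$ is a normal matrix plus $O(|K|/\la)$. The normal matrix has the double eigenvalue $-\nu|K|^2$ on the velocity, and the eigenvalues $\pm i\vp(K)-m|K|^{2\al}$ on the magnetic field. The perturbation is off-diagonal with respect to this splitting. Hence $\mathcal L(k_j)$ has a simple eigenvalue
\[
\Lambda_j=-i\om_j-mr_j+O(n^C\la^{-2}),
\]
at distance at least $c$ from the others. We normalize its eigenvector $V_j$ by $b=1$.

We start with $\cW=\sum z_jV_je^{ik_j\cdot\mathbf x}+\text{c.c.}$ and $\dot z_j=\Lambda_jz_j$, and remove the error degree by degree. The coefficient of $z^a\bar z^{a'}$, with $l=a-a'$, requires inverting
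\[
a\cdot\Lambda+a'\cdot\bar\Lambda-\mathcal L(K_l).
\]
There are three cases.

If $l\equiv0$, then $K_l=0$. The error vanishes because $\mathcal N$ has mean zero, and we put $\cW_{aa'}=0$.

If $l\equiv\one_j$, we remove the spectral component of the error along $V_j$ by adding a multiple of $z^a\bar z^{a'}$ to $\dot z_j$. We then solve for $\cW_{aa'}$ in the complementary spectral subspace. The case $l\equiv-\one_j$ is the conjugate one.

Otherwise, regularity shows that $|\Om_l\pm\vp(K_l)|$ and $|\Om_l|+\nu|K_l|^2$ are moderately positive. All perturbations of these divisors are negligible, so the inverse is moderate.

This proves (a) and (c). The procedure determines the coefficients uniquely, which together with \eqref{class} gives (d).

The terms added to $\dot z_j$ have odd degree, and by \eqref{class} each contains an amplitude with index $j$ or $j'$. The cubic coefficients differ from those of Lemma \ref{ham} by $O(n^C(\ve^2+m+\la^{-1}))$. Since $m\le\ve^2$ and $\la^{-1}\le\ve^2$, we obtain (b).
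\end{proof}

We introduce the \emph{actions} $N_j=|z_j|^2/\om_j$ and the slow time $\theta=2mt$. By (b) and \eqref{H}, a spectator satisfies
\begin{equation}\label{free}
\frac d{d\theta}\log N_j=-r_j+\text{negligible}.
\end{equation}
If there is only one pair, this holds for all the waves.

\subsection{Complete transfer from one pair to another}

We consider two types of families. In \emph{type I} there are two pairs, and the first consists of one wave counted twice. In \emph{type II} there are three pairs of distinct waves. Initially only the first pair and the spectators are present. At a time $\theta_0$, to be chosen in an interval $\mathcal J$ of length $o(1)$, we give tiny amplitudes to the other pairs. The aim is to move all the action of the first pair to the second. In type II this imposes two conditions, and the third pair supplies a second shooting parameter.

Let $N_0\asymp\ve^2$ be half the total action of the first pair at the midpoint of $\mathcal J$, and let $\om=\Om_0/2$. Number the waves so that the $i$th pair is $(2i-1,2i)$, and set
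\[
a_j=\frac{z_j}{\sqrt{\om_jN_0}},\qquad\tau=\om^2N_0(t-t_0),
\]
where $t_0$ corresponds to $\theta_0$. In type I the repeated wave is represented by $a_1=a_2=z_1/\sqrt{2\om_1N_0}$, and $a_5=a_6=0$. Put
\begin{gather*}
I_i=\tfrac12(|a_{2i-1}|^2+|a_{2i}|^2),\qquad M_i=|a_{2i-1}|^2-|a_{2i}|^2,\\
Z_i=a_{2i-1}a_{2i},\qquad I=I_1+I_2+I_3.
\end{gather*}
Note that $|Z_i|^2=I_i^2-M_i^2/4$.

For $0\le\tau\le n^2$ the time $\theta$ changes negligibly, so we freeze the actions of the spectators at $\theta_0$. Then \eqref{ode} reads $a_j'=-i\,\p H/\p\bar a_j$, up to a negligible multiple of $|a_j|+|a_{j'}|$, where
\[
H=H_0(I_1,I_2,I_3)+2\Re\sum_{i<j}d_{ij}Z_i\bar Z_j+H_1.
\]
Here $H_0$ is a quadratic polynomial, and $H_1$ collects the terms that contain some $M_i$. The flow of $H$ conserves $I$ and every $M_i$. We may subtract a multiple of $I$ from $H_0$, since this only multiplies all the $Z_i$ by a common phase.

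We assume that, after this subtraction, the coefficients of $H_0$ and of all the terms of $H$ of degree four in $a$ are bounded. Define the energy mismatch
\[
h(\theta_0)=H_0(I,0,0)-H_0(0,I,0)\quad\text{at }\tau=0.
\]
We make three more assumptions. The strict inequalities in (T1) and (T2) are uniform in $n$.
\begin{enumerate}
\item[(T1)] $H_0(1-x,x,0)-H_0(1,0,0)=\gamma x(1-x)+o(1)$ for $0\le x\le1$, where $|\gamma|<2|d_{12}|$.
\item[(T2)] In type II,
\[
|(\p_3-\p_1)H_0(1,0,0)|<2|d_{13}|,\qquad(\p_3-\p_2)H_0(0,1,0)<-2|d_{23}|.
\]
\item[(T3)] In type I, $h$ has opposite signs and moderately positive modulus at the two ends of $\mathcal J$. In type II the initial value of $M_1$ has this property, and throughout $\mathcal J$ we have $|M_1|\le n^{-10}$ and $h=-(1+o(1))n^{-4}$.
\end{enumerate}
Condition (T2) says that the third pair is unstable before the transfer and stable after it.

\begin{lemma}\label{transfer}
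Under these assumptions and for large $n$, one can choose $\theta_0\in\mathcal J$ and seeds with $I_2,I_3\le e^{-n^{5/4}}$ such that, at some time $\tau\le Cn^{3/2}$,
\[
I_1\le e^{-cn^{3/2}},\qquad I_3\le Cn^{-3}.
\]
Up to that time $I$ changes negligibly, and $M_2$ and $M_3$ are negligible.
\end{lemma}

\begin{proof}
Our seeds have $M_2=M_3=0$, so the last assertion follows from the conservation laws. Put
\[
\Pi_i=\sum_{j\ne i}d_{ij}Z_j,\qquad W_i=\Pi_i\bar Z_i,\qquad Y_i=\Im W_i.
\]
Then
\begin{equation}\label{IZ}
I_i'=2Y_i+O(\varpi I_i),\qquad Z_i'=-i(\p_iH_0\,Z_i+2I_i\Pi_i)+O(\varpi I_i),
\end{equation}
where $\varpi$ is negligible in type I and $\varpi=n^{-10}$ in type II. Hence $H-H_1$ has derivative $O(\varpi)$.

Fix a small constant $\vartheta>0$. Suppose that $I_j=1+O(\vartheta)$ and that the other two actions are $O(\vartheta)$. Then for $i\neq j$, \eqref{IZ} gives
\[
Y_i'=2d_{ij}^2I_i+(\p_i-\p_j)H_0\,\Re W_i+O(\vartheta)I_i.
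\]
Since $|W_i|\le(|d_{ij}|+O(\vartheta))I_i$, conditions (T1) and (T2) imply
\begin{equation}\label{hyp}
Y_i'\ge cI_i\qquad\text{for }(i,j)=(2,1),\ (3,1),\ (1,2).
\end{equation}

\emph{Step 1: departure.} Take $I_2(0)=e^{-n^{3/2}}$. In type II, let $I_3(0)\in[0,e^{-n^{5/4}}]$ be the second parameter. For $i=2,3$ choose
\[
a_{2i}=\sqrt{I_i},\qquad Z_i=-iI_i\,\frac{d_{1i}Z_1}{|d_{1i}Z_1|}.
\]
Then $Y_i\ge cI_i$ at $\tau=0$. By \eqref{hyp}, $Y_i-c_1I_i$ is nondecreasing if $c_1>0$ is small. Thus $cI_i\le I_i'\le CI_i$ for $i=2,3$, up to the first time $\tau_1\le Cn^{3/2}$ at which $I_2=\vartheta$ or $I_3=n^{-3}$. This time depends continuously on the parameters.

Let $\mathcal U$ be the closed set of parameters for which $I_2(\tau_1)=\vartheta$. It contains the edge $I_3(0)=0$. It does not meet the edge $I_3(0)=e^{-n^{5/4}}$, where $\tau_1\le Cn^{5/4}$. On its relative boundary we have $I_3(\tau_1)=n^{-3}$. In Steps 2 and 3 the parameters belong to $\mathcal U$.

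\emph{Step 2: passage.} Consider any subsequential limit of \eqref{IZ} as $n\to\infty$, with time measured from $\tau_1$. It has $I_3=0$, $I_1+I_2=1$, $|Z_i|=I_i$ and $\gamma I_1I_2+2\Re W_2=0$. Since $Y_2>0$ initially, it follows that
\[
I_2'=2Y_2=-2Y_1=\sqrt{4d_{12}^2-\gamma^2}\;I_1I_2.
\]
Let $\tau_2-\tau_1$ be the time this equation takes to go from $I_2=\vartheta$ to $I_1=\vartheta$. For large $n$ we then have $I_1(\tau_2)=\vartheta+o(1)$, $Y_1(\tau_2)<0$ and $I_3(\tau_2)\asymp I_3(\tau_1)$.

\emph{Step 3: arrival.} Let $\tau_*$ be the first zero of $Y_1$ in $[\tau_2,\tau_2+n^{3/2}]$, or the right endpoint if there is none. On $[\tau_2,\tau_*]$ we have $I_1\le2\vartheta$ by \eqref{IZ}. Define
\[
\Psi=H_0(0,I_1+I_2,I_3)-H_0(0,I,0)+2d_{23}\Re Z_2\bar Z_3.
\]
As long as $I_3\le n^{-2}$, condition (T2) gives $-\Psi\asymp I_3$, and \eqref{hyp} gives $\int I_1\,d\tau\le C\vartheta$. When $\varpi=0$, the derivative $\Psi'$ is a polynomial in the variables of \eqref{IZ}. It vanishes if either the first or the third pair vanishes. Hence
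\[
|\Psi'|\le C(I_1+\varpi)I_3.
\]
By Gronwall's inequality and continuity, $I_3\asymp I_3(\tau_1)$ on $[\tau_2,\tau_*]$. Thus \eqref{hyp} holds on this interval. Since $I_1>0$, the time $\tau_*$ depends continuously on the parameters.

At time $\tau_*$ put
\[
\Phi_1=M_1,\qquad\Phi_2=H-H_1-H_0(0,I,0)-\Psi.
\]
By the conservation laws, $\Phi_1-M_1(0)$ is negligible and
\begin{equation}\label{phi2}
\Phi_2=h-\Psi+O(n^2\varpi).
\end{equation}
Directly from the definition we also have
\[
\Phi_2=(\gamma+O(\vartheta))I_1+2\Re W_1.
\]
Suppose that $\Phi_1=\Phi_2=0$. Then $|W_1|=(|d_{12}|+O(\vartheta))I_1$, so (T1) gives $|Y_1(\tau_*)|\ge cI_1(\tau_*)>0$. Therefore $\tau_*=\tau_2+n^{3/2}$. By \eqref{hyp} we have $|Y_1|'\le-c|Y_1|$ on $[\tau_2,\tau_*]$, and so $I_1(\tau_*)\le e^{-cn^{3/2}}$.

\emph{Step 4: shooting.} It remains to find a zero of $(\Phi_1,\Phi_2)$. In type I we have $\Phi_1=\Psi=0$, and the zero is given by \eqref{phi2}, (T3) and the intermediate value theorem.

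In type II, \eqref{phi2} shows that $\Phi_2<0$ on the edge $I_3(0)=0$. On the relative boundary of $\mathcal U$ it gives $\Phi_2\ge cn^{-3}-Cn^{-4}>0$. By Tietze's theorem we extend $\Phi_1$ and $\Phi_2$ continuously to the whole parameter rectangle, keeping $\Phi_1-M_1(0)$ negligible and $\Phi_2>0$ outside $\mathcal U$. By (T3), $\Phi_1$ has opposite signs on the two edges $\theta_0\in\p\mathcal J$. The function $\Phi_2$ has opposite signs on the other two edges. The Poincar\'e--Miranda theorem gives a common zero, which must lie in $\mathcal U$.
\end{proof}

\section{Singularity formation}\label{sec3}

\subsection{One step of the cascade}

Fix a small $\delta>0$, and let $P,S,D,\rho,v$ be as in Lemma \ref{shape}. Put
\[
Q=n^{1/\al},\qquad\zeta=\zeta_n=Q^{-100}.
\]
A \emph{state} consists of a scale $\la$, two wave vectors $P^+$ and $-P^-$ in $\la^{-1}\Gamma$, and their amplitudes $z^\pm$. We write $\ve=|z^+|$ and denote the actions by $N^\pm$. The state is \emph{$(n,p,\Theta)$-admissible} if it satisfies the following conditions.
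\begin{enumerate}
\item[(A1)] $|P^+-P|\le n^{-2}$. The vector $P^+-P^--\zeta v$ has length at most $\zeta n^{-1/2}$, and its scalar product with $g_2$ has modulus at most $\zeta n^{-1}$.
\item[(A2)] The two waves form a regular family of order $3^6p$, with lower bound $n^{-C_p}$.
\item[(A3)] $\log(N^+/N^-)=\Theta\zeta$.
\end{enumerate}

The constant $C_p$ is fixed as follows. Let $K_0=O(\zeta)$, $|K_{0x}|\ge c\zeta$ and $\Om_0\asymp1$. The integer combinations of the pair $(k,K_0-k)$ have the form $j(k,\vp(k))+i(K_0,\Om_0)$. Those with $j=0$ and $i\ne0$ have $|\cD|\ge c$. For the others we use Lemma \ref{arc}. It shows that any bounded arc of $\mathcal C$ of length $n^{-3}$ contains a subarc of moderately positive length on which (A2) holds. The exponent depends only on $p$, $\al$ and $\delta$. We take $C_p$ larger than this exponent, to allow for bounded rescalings and negligible perturbations.

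Taking $K_0=\zeta v$ and $\Om_0=2\vp(P)$, and rounding to the lattice, we see that admissible states exist for all large $n$. Their $\la$ and $\ve$ may be any numbers satisfying \eqref{H}.

\begin{proposition}\label{step}
Fix $c_0>0$, $p,p'\ge3$ and $\Theta,\Theta'>0$. For large $n$, every $(n,p,\Theta)$-admissible state satisfying \eqref{H} can be joined to an $(n+1,p',\Theta')$-admissible state with $\la'=(\rho+o(1))\la$, by a chain of boundedly many solutions of systems \eqref{ode} of order $p$. At each junction of the chain we only add or delete waves of amplitude at most $e^{-cn^{5/4}}$. Along the chain $\sum|z_j|^2\asymp\ve^2$. The duration of the chain in the time $\theta$, and the number
\[
\log\frac{\rho^2\ve^2}{2\ve'^2},
\]
both lie between $c(\Theta+\Theta')$ and $C(\Theta+\Theta')$, where $c$ and $C$ depend only on $\al$ and $\delta$.
\end{proposition}

\begin{proof}
\emph{Step 1: the wave vectors.} We first choose exactly resonant vectors. Each new pair is taken from a short arc by Lemma \ref{extend}. There are six new pairs, so all the families used below are regular of order $p$.

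Choose $S^+=S+O(n^{-2})$ with $G(S^+,P^+)=0$. Since $g_1$ and $g_2$ are independent, we can then choose $S^-=S^++O(\zeta)$ with $G(S^-,P^-)=0$ and
\begin{equation}\label{choice}
g_2\cdot(S^+-S^-)=\rho\,\zeta_{n+1}\,g_2\cdot v+O(\zeta n^{-2}).
\end{equation}
Subtracting the two equations $G=0$ and using (A1), we get
\[
g_1\cdot(S^+-S^-)=\zeta\,g_2\cdot v+O(\zeta/n).
\]
Put $D^\pm=2P^\pm-S^\pm$. By Lemma \ref{shape}(iii),
\begin{equation}\label{asym}
S^+-S^-=\rho\zeta v+O(\zeta/n),\qquad D^+-D^-=(2-\rho)\zeta v+o(\zeta).
\end{equation}
Write $r(k)=|k|^{2\al}$. Then
\begin{equation}\label{rates}
r(S^+)-r(S^-)\asymp\zeta,\qquad|r(D^+)-r(D^-)|\asymp\zeta.
\end{equation}
The first components of both vectors in \eqref{asym} have modulus at least $c\zeta$. So Lemma \ref{extend} applies to the pairs $(D^+,-D^-)$ and $(S^+,-S^-)$.

To $(D^+,-D^-)$ we adjoin a second pair with $k_y=-Q+O(1)$ and a third with $k_y=-Q^2+O(1)$.

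The curve $\mathcal C$ of $(S^+,-S^-)$ meets the ray through $P$ at a point $\rho'P$, where $\rho'=\rho+O(n^{-2})$. We adjoin a second pair $(\rho'P'^+,-\rho'P'^-)$ with $P'^+=P+O(n^{-3})$. We take it from a subarc on which (A2) holds with $p'$. We also adjoin a third pair with $k_y=Q^2+O(1)$.

Set $\la'=\rho'\la$. By \eqref{choice} and \eqref{asym}, the vectors $P'^\pm$ satisfy (A1) for $n+1$, with room to spare. Lattice versions will be chosen just before each transfer, by \eqref{detune}. The changes are negligible and do not affect the properties above.

\emph{Step 2: two transfers of type I.} We perform
\[
(P^+,P^+)\to(S^+,D^+)\qquad\text{and then}\qquad(-P^-,-P^-)\to(-S^-,-D^-),
\]
with $\mathcal J=[\zeta^3,2\zeta^3]$ and $\mathcal J=[L,L+\zeta^3]$ respectively. The delay $L$ is defined by
\begin{equation}\label{lag}
\Theta\zeta-(r(D^+)-r(P^-))L-(r(D^+)-r(D^-))\zeta=0.
\end{equation}
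Thus $L=(1+o(1))\Theta\zeta/(r(D)-1)>0$.

We check the hypotheses of Lemma \ref{transfer}. Let the subscripts $P,S,D$ denote the three waves taking part. A positive multiple of $h$, with factor comparable to $\ve^2$, is
\[
2\om_P-\om_S-\om_D+\sum_i|z_i|^2(2\om_Pc_{iP}-\om_Sc_{iS}-\om_Dc_{iD})-\tfrac12c_{SD}\om_S\om_DN_P.
\]
The sum runs over the spectators. These are $-P^-$ in the first transfer, and $S^+,D^+$ in the second.

We have $\om_D=O(\delta)$ and $|z_{D^+}|^2=O(\delta\ve^2)$. The coefficient $c_{ij}$ of two nearly opposite waves is $o(1)$. By \eqref{free} and Lemma \ref{shape}(i), the $\theta$ derivative of the expression above is $\pm2\om_Pc_*\ve^2$, up to an error that is an arbitrarily small multiple of $\ve^2$ for small $\delta$ and large $n$. We choose the detuning so that $h$ is negligible at the midpoint of $\mathcal J$. Then (T3) holds. Condition (T1) holds for small $\delta$, because
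\begin{align*}
\om^2\gamma&=2\om_P(c_{PS}\om_S+c_{PD}\om_D)-c_{SD}\om_S\om_D=O(\delta),\\
\om^2|d_{12}|&=2|d|\,\om_P\sqrt{\om_S\om_D}\asymp\sqrt\delta.
\end{align*}

After each transfer we delete the emptied wave. Each new wave has half the action of the old one, up to a negligible relative error. Let $x_S$ be the logarithm of the ratio of the actions of $S^+$ and $-S^-$, and define $x_D$ in the same way. By \eqref{free}, for $X=S,D$,
\[
x_X(\theta)=\Theta\zeta-(r(X^+)-r(P^-))L-(r(X^+)-r(X^-))(\theta-L)+O(\zeta^3).
\]
By \eqref{rates} and \eqref{lag}, $x_D$ vanishes at a time $\theta_D=L+\zeta+O(\zeta^2)$. Since $|S|<|D|$, we have $x_S(\theta_D)\asymp\Theta\zeta$. So $x_S$ vanishes at a later time $\theta_S\asymp\Theta$. Both functions cross zero with speed comparable to $\zeta$.

\emph{Step 3: the hypotheses for the transfers of type II.} We perform a transfer of type II from $(D^+,-D^-)$ near $\theta_D$, and another from $(S^+,-S^-)$ near $\theta_S$.

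In each case the three pairs are within $O(\zeta)$ of exactly opposite pairs with a common time frequency. For those pairs the denominators in \eqref{tree} are bounded away from zero, and all wave vectors are $O(Q^2)$. Since $\zeta=Q^{-100}$, Lemma \ref{opposite} gives the coefficients up to $o(1)$. In particular they are bounded. The spectators enter only the linear part of $H$, which we control by \eqref{detune}.

We choose the first detuning so that $h=-(1+o(1))n^{-4}$ at $\theta_D$, respectively at $\theta_S$. We take $\mathcal J$ centered at this time, with length a sufficiently high power of $n^{-1}$. Then (T3) holds.

In (T1) we have $\gamma=2(c_{13}+c_{14})+o(1)$ and $d_{12}=d+o(1)$. For the pair $(S^+,-S^-)$, (T1) is Lemma \ref{shape}(ii). For $(D^+,-D^-)$ it follows from \eqref{limit}, because $\mu=D_y/|D|\in(0,1)$ gives $8\mu^2<4\mu(1+\mu)$.

Let $\mu_1$ and $\mu_2$ be the limiting cosines, as in Lemma \ref{opposite}, of the first and the second pair with the third. We choose the other detuning so that the linear coefficients of $I_3$ and $I_1$ in $H_0$ differ by $2\beta+o(1)$, for a constant $\beta$. By \eqref{limit}, (T2) becomes
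\[
|\beta-8\mu_1^2|<4\mu_1(1+\mu_1),\qquad\beta-8\mu_2^2<-4\mu_2(1+\mu_2).
\]
Both inequalities hold if
\[
-4\mu_1(1-\mu_1)<\beta<-4\mu_2(1-\mu_2).
\]
Such a $\beta$ exists in both cases. In the first, $\mu_1=D_y/|D|\in(0,1)$ and $\mu_2=1$. In the second, $\mu_1=S_y/|S|\approx0.28$ and $\mu_2=P_y\approx0.877$.

\emph{Step 4: removing the by-products.} After the transfer near $\theta_D$ we delete $D^+$ and $-D^-$. The Hamiltonian part of \eqref{ode} conserves the total action of the four new waves. Each of them has $r_j\ge cQ^{2\al}=cn^2$. After a further time $n^{-1/2}$ in $\theta$ their amplitudes are therefore at most $e^{-cn^{3/2}}$, and we delete them. This happens before $\theta_S$. Meanwhile $S^+$ and $-S^-$ are spectators and obey \eqref{free}.

\emph{Step 5: the new state.} After the transfer near $\theta_S$ we delete $S^+$ and $-S^-$. We must show that the third pair now decays without drawing on the second.

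We keep the notation of Lemma \ref{transfer}, and subtract from $H$ its terms that are constant multiples of $M_2$ and $M_3$. Let $\widetilde\Psi$ be $H$ minus the value of $H$ at $a_5=a_6=0$, with $|a_3|^2$ and $|a_4|^2$ each increased by $I_3$. The subtracted value depends only on $I$ and $M_2$. So $\widetilde\Psi$ is exactly conserved by the Hamiltonian flow.

As long as $I=1+o(1)$ and $M_2,I_3=o(1)$, the identities $c_{13}=c_{24}$ and $c_{14}=c_{23}$ of Lemma \ref{opposite}, applied to the second and third pairs, give
\[
\widetilde\Psi=\big((\p_3-\p_2)H_0(0,1,0)+o(1)\big)I_3+2d_{23}\Re Z_2\bar Z_3.
\]
Thus $-\widetilde\Psi\asymp I_3$ by (T2). Only the damping and the remainders $\mathcal R_j$ change $\widetilde\Psi$. We have $r_5/r_6\to1$, $r_5\ge n^2$ and $r_3,r_4=O(1)$. Together with Lemma \ref{reduce}(b), this gives
\[
\frac{d\widetilde\Psi}{d\theta}=-r_5\big(\widetilde\Psi+o(I_3)\big).
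\]
Hence $I_3$ decays at rate at least $r_5/2$, and $\int r_5I_3\,d\theta=O(n^{-3})$. Also $|dM_2/d\theta|\le C(\zeta+|M_2|)$. By continuity these estimates hold for a time $n^{-1/2}$. At the end of this time $I_3\le e^{-cn^{3/2}}$, $I_2=1+o(1)$ and $M_2=O(\zeta n^{-1/2})$. We delete the third pair.

Only the new pair remains. Since $v\cdot P<0$, we have $r(\rho'P'^-)-r(\rho'P'^+)\asymp\zeta$. By \eqref{free}, the logarithm of the ratio of its actions reaches $\Theta'\zeta_{n+1}$ after a time comparable to $\Theta'$. We stop there, so that (A3) holds.

The main waves lose half of their action in Step 2. Apart from factors $1+o(1)$, their only other loss is the damping, which acts at a rate comparable to $1$. The time frequency has been multiplied by $\rho^2+o(1)$. Since $|z|^2=\om N$, the estimate of $\ve'$ follows.
\end{proof}

The next lemma will move the error from the induction equation to the momentum equation.

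\begin{lemma}\label{move}
Let $B$ and $g$ be smooth, divergence free and independent of $x_3$. Suppose that $B-e$ and $g$ have mean zero and that $|B-e|\le\frac12$. Then there is a smooth divergence free $u'$ with $\nabla\times(u'\times B)=g$, which depends linearly on $g$ at each time. Moreover
\[
\|u'\|_j\le C_j(1+\|B\|_{j+C})^{C_j}\|g\|_{j+C},
\]
where $\|\cdot\|_j$ is the supremum, at the given time, of all space-time derivatives of order at most $j$.
\end{lemma}

\begin{proof}
Write $g=(\tilde g_y,-\tilde g_x,g_3)$ with $\tilde g$ of mean zero, and $u'=(\Phi_y,-\Phi_x,u_3')$. We have to solve
\[
B\cdot\nabla\Phi=\tilde g,\qquad B\cdot\nabla u_3'=g_3+u'\cdot\nabla b.
\]
Both right sides have mean zero. Since $\psi_y\ge\frac12$, the map $(x,y)\mapsto(x,\psi)$ is a diffeomorphism of the torus. In the new coordinates $B\cdot\nabla=\psi_y\p_x$. After division by $\psi_y$, the right sides have mean zero with respect to $dx\,d\psi$. By \eqref{dio}, $\p_x$ can be inverted on such functions with a fixed loss of derivatives. The estimate follows from the chain rule.
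\end{proof}

\subsection{Fractional resistivity $0<\al<1$}

\begin{proof}[Proof of Theorem \ref{thmA}]
If $\ve\asymp\la^{-s_0}$, the conditions on $s_0$ give \eqref{H} for some $c_0>0$. We first keep $\ve\la^{s_0}$ between two constants.

Take $\delta$ so small that $\rho^{2+2s_0}>2$. By Proposition \ref{step} there is a small $\Theta_0$ such that $\ve\la^{s_0}$ increases in every step with $\Theta=\Theta'=\Theta_0$. There is also a large $\Theta_1$ such that it decreases in every step with $\Theta'=\Theta_1$. In all steps with $\Theta,\Theta'\in\{\Theta_0,\Theta_1\}$ it changes by a bounded factor.

We start at a large index $n_0$ from an admissible state with $\la_{n_0}=\rho^{n_0}$, $\ve_{n_0}=\la_{n_0}^{-s_0}$ and $\Theta=\Theta_0$. At step $n$ we choose $\Theta'=\Theta_1$ if $\ve_n\la_n^{s_0}>1$, and $\Theta'=\Theta_0$ otherwise. Then $\ve_n\asymp\la_n^{-s_0}$ for all $n$, so the iteration never stops.

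At step $n$ we use the order $p_n=\lceil(4q_n+4)/c_0\rceil$, where $q_n$ is a nondecreasing sequence of integers tending to infinity. We let it grow so slowly that Proposition \ref{step} applies with $(p,p')=(p_n,p_{n+1})$, and that every moderate factor occurring at step $n$ is at most $\la_n^{1/q_n}$.

In the original time, step $n$ has length comparable to $\la_n^{-2\al}$. For large $n_0$ the total length is less than $\frac12$, and we translate time so that the steps accumulate at $t=1$. Then
\begin{equation}\label{time}
1-t\asymp\la_n^{-2\al}\qquad\text{during step }n.
\end{equation}

Each member of each chain gives an approximate solution $\cW(z(t))$. We extend it by one unit of the rescaled time at both ends. The right side of \eqref{ode} has a bounded Lipschitz constant on $|z|\le C\ve$. By Lemma \ref{reduce}(d), two consecutive members therefore differ on their overlap by $O(n^C\ve_n^{p_n+1})$, and the same holds for their derivatives. This bound covers a change of order between steps. It also covers the added and deleted waves, whose amplitudes are at most $e^{-cn^{5/4}}$. We join the members by a smooth partition of unity in time. We also cut off the first member on its backward extension, so that $(u,B)=(0,e)$ at all earlier times.

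We obtain smooth fields $(u,B)$ on $[0,1)$. They solve the unforced momentum and induction equations with divergence free, mean zero errors $f_0$ and $g$. In the original variables each derivative costs at most $\la_n^3$. By Lemma \ref{reduce}(c) and the choice of $p_n$, during step $n$ we have
\begin{equation}\label{flat}
\|f_0\|_{q_n}+\|g\|_{q_n}\le\la_n^{-q_n},\qquad\|(u,B-e)\|_j\le\la_n^{3j}\quad(j\le q_n).
\end{equation}
Lemma \ref{reduce}(a) gives $|B-e|\le\frac12$. For each fixed $s\ge0$ it also gives
\begin{equation}\label{norms}
\|B-e\|_{H^s}\ge c_s\ve_n\la_n^s,\qquad\|u\|_{C^{1+s}}+\|B-e\|_{C^s}\le\ve_n\la_n^{s+o(1)}.
\end{equation}
For the lower bound we used that the waves are orthogonal and that $\sum|z_j|^2\asymp\ve_n^2$.

Let $u'$ be given by Lemma \ref{move}. Then $(u+u',B)$ satisfies the induction equation exactly. It satisfies the momentum equation with
\[
f=f_0+\p_tu'-\nu\Delta u'+u\cdot\nabla u'+u'\cdot\nabla u+u'\cdot\nabla u'.
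\]
By \eqref{flat}, for fixed $j$ and large $n$ we have
\[
\|u'\|_j+\|f\|_j\le\la_n^{C_j-q_n}\qquad\text{during step }n.
\]
Hence all derivatives of $u'$ and $f$ tend to zero as $t\to1$. Extended by zero, $f$ belongs to $C_c^\infty(\T^3\times(0,\infty))$. The estimate \eqref{rate} and the H\"older bounds follow from \eqref{time} and \eqref{norms}. By uniqueness, there is no global smooth solution with these data and this force.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Lemma \ref{reduce} and its proof remain valid when the velocity is omitted. The rest of the construction uses only that lemma. It gives a field $B$ that solves the unforced equation \eqref{emhd} with an error $g$ satisfying \eqref{flat}. We take $F=\nabla\times(-\Delta)^{-1}g$.
\end{proof}

\subsection{Full resistivity $\al=1$}

\begin{proof}[Proof of Theorem \ref{thmC}]
Now $m=\eta$. Put $c_0=1/(6N+12)$. By Proposition \ref{step} we can fix $\delta$, and then $\Theta=\Theta'$, so small that in every step
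\[
(\la'/\la)^{-c_0}\le\ve'^2/\ve^2\le1.
\]
We start at $t=0$ from an admissible state with $\la=\eta^{-1}$, $\ve^2=\eta^{2/3}$ and $n=\lfloor\log_\rho\la\rfloor$. We stop at the first state with $\la\ge\eta^{-N-1}$. Up to that point
\[
\eta^{-1}\le\la\le\eta^{-N-2},\qquad\eta^{5/6}\le\ve^2\le\eta^{2/3}.
\]
The three ratios in \eqref{H} are thus at most $\eta^{1/6}\le\la^{-c_0}$. So all the steps can be carried out if $\eta$ is small. Their total duration is $T\le C\sum(\eta\la_n^2)^{-1}\le C\eta$.

We use the fixed order $p=\lceil(4q+4)/c_0\rceil$, with $q$ large in terms of $s$. We join the pieces and apply Lemma \ref{move} as before, but without the initial cutoff. By \eqref{flat}, $\|f\|_s+\|u'\|_s\le\la^{-1}\le\eta$. The initial data have $H^s$ norm at most $C\eta^{1/3-s}\le\eta^{-s}$. At the final time,
\[
\|\nabla\times B(T)\|_{L^2}\ge c\,\ve\la\ge c\,\eta^{5/12-N-1}\ge\eta^{-N}.\qedhere
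\]
\end{proof}

\begin{remark}
The proof shows why this cascade stops at $\al=1$. In the original variables a transfer proceeds at the rate $\ve^2\la^2$, and the resistivity acts at the rate $\eta\la^{2\al}$. For $\al<1$ the first rate stays ahead although $\ve$ decays. For $\al=1$ it stays ahead only while $\ve^2\gg\eta$. Our waves fill the torus, so their amplitude is limited by the energy, which decreases at every step.
\end{remark}

\end{document}
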